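\documentclass[10pt, leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ten}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}

\title{Maximal amenability from finite free Fisher information}
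\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if self-adjoint operators $X_1,\dots,X_n$ have finite free Fisher information, then $W^*(X_1)$ is maximal amenable in $W^*(X_1,\dots,X_n)$. In fact, it contains every subalgebra that meets it diffusely and is amenable or has property Gamma. Finite free entropy does not suffice for this. We also prove amenable absorption for inclusions of $q$-Araki-Woods algebras of any dimension, provided the smaller representation has a bounded generator. In particular, the generator subalgebra of a $q$-Gaussian factor is maximal amenable for every $q\in(-1,1)$, which was known for $|q|<1/9$. The main step uses one-sided free difference quotients to turn the $L^2$-decay of unitary averages into a uniform estimate.
\end{abstract}

\maketitle

\section{Introduction}

In 1983, Popa answered a question of Kadison by showing that the abelian subalgebra generated by one free generator is maximal amenable in a free group factor \cite{Pop83}. His analysis of central sequences was later carried over to the radial subalgebra \cite{CFRW10}. Houdayer extended it to tracial free products, where he also treated subalgebras with property Gamma \cite{Hou15}. A second method, based on central states, was introduced by Boutonnet and Carderi \cite{BC15} and applied to free products by Ozawa \cite{Oza15} and by Boutonnet and Houdayer \cite{BH18}. A third, due to Hayes, Jekel, Nelson, and Sinclair, uses concentration of measure for random matrices \cite{HJNS21}. These results rest on a group, a free product decomposition, or a well-behaved matrix model.

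The $q$-Gaussian algebras of Bo\.zejko and Speicher \cite{BS91,BKS97} deform the free group factors, and they come with none of these structures. Each unit vector $e$ in the underlying real Hilbert space gives a \emph{generator subalgebra} $W^*(s_q(e))$, which for $q=0$ is Popa's example. Ricard proved that it is maximal abelian \cite{Ric05}. Its singularity was established in \cite{Wen17,BM17}. Parekh, Shimada, and Wen then constructed a Riesz basis adapted to this subalgebra and proved maximal amenability for $|q|<1/9$ \cite{PSW18}. As far as we know, the remaining values of $q$ have stayed open.

Finitely generated $q$-Gaussian algebras belong to a much larger class, namely the algebras generated by tuples with finite free Fisher information \cite{Voi98,MS23}. Dabrowski proved that such algebras are factors without property Gamma \cite{Dab10}. Dabrowski and Ioana obtained primeness and absence of Cartan subalgebras under additional hypotheses \cite{DI16}. Recently, Amrutam, Jekel, and Wasilewski \cite{AJW26} and Kumar, Lu, and Wang \cite{KLW26} used conjugate variables to prove averaging properties in operator norm. For free Gibbs laws with suitably convex potentials, the position of a single generator can be understood through triangular transport \cite{Jek22}. We know of no such result that assumes only finite free Fisher information.

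We show here that this hypothesis already gives the conclusions of Popa and Houdayer. Subalgebras are always unital von Neumann subalgebras. We say that a subalgebra $Q$ of a tracial von Neumann algebra $(M,\tau)$ is \emph{asymptotically centralized} if there are unitaries $w_k\in M$ such that
\begin{equation}\label{eq:central}
w_k\to0\ \text{ weakly},\qquad \norm{w_kx-xw_k}_2\to0\quad\text{for all }x\in Q.
\end{equation}
For example, this holds if $Q$ is a $\mathrm{II}_1$ factor with separable predual and property Gamma, or if $Q'\cap M$ is diffuse.

\begin{theorem}\label{thm:main}
Let $(M,\tau)$ be a tracial von Neumann algebra generated by self-adjoint elements $X_1,\dots,X_n$, $n\geq2$, with finite free Fisher information. Put $B=W^*(X_1)$. Let $Q\subseteq M$ be a subalgebra such that $Q\cap B$ is diffuse. If $Q$ is amenable or asymptotically centralized, then $Q\subseteq B$. In particular, $B$ is maximal amenable in $M$.
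\end{theorem}

The conjugate variables are only assumed to lie in $L^2$. The theorem therefore covers finitely generated $q$-Gaussian and mixed $q$-Gaussian algebras, free Gibbs laws with nonconvex potentials, and semicircular perturbations of arbitrary tuples (Corollary~\ref{cor:examples}). It becomes false if finite free Fisher information is replaced by finite free entropy (Proposition~\ref{prop:entropy}).

Our second result works directly on the Fock space. It allows infinitely many generators and nontracial vacuum states. We write $M_q(\cH_\R,U)$ for Hiai's $q$-Araki-Woods algebra \cite{Hia03}, where $U_t=A_U^{it}$. A subalgebra is \emph{with expectation} if it is the range of a faithful normal conditional expectation.

\begin{theorem}\label{thm:q}
Let $q\in(-1,1)$, and let $U$ be a strongly continuous orthogonal representation of $\R$ on a separable real Hilbert space $\cH_\R$. Let $\cK_\R\subseteq\cH_\R$ be a closed invariant subspace such that $A_U$ is bounded on its complexification. Put $M=M_q(\cH_\R,U)$ and $N=M_q(\cK_\R,U)$. Let $Q\subseteq M$ be an amenable subalgebra with expectation. If $Q\cap N$ contains a diffuse subalgebra with expectation in $M$, then $Q\subseteq N$.

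In particular, for every $q\in(-1,1)$ and in every dimension, the generator subalgebras of the $q$-Gaussian algebra are maximal amenable.
\end{theorem}

The condition on $A_U$ is automatic if $\cK_\R$ is finite-dimensional or if $U$ is trivial on $\cK_\R$.

The proofs are modelled on \cite{KLW26}. There, following \cite{AJW26}, unitary averages are first shown to decay in $L^2$, and this decay is then upgraded to a uniform one. Both stages rely on a bound for the one-sided difference quotient $(\id\ten\tau)\partial$ \cite[Proposition~3.3]{KLW26}, whose tracial prototype is due to Dabrowski \cite{Dab10}. We average tensors instead of operators. If $u$ is a Haar unitary, then $\frac1L\sum_{m=1}^Lu^ma\ten cu^{-m}$ tends to $0$ in $L^2(M)\ten L^2(M)$. This says nothing by itself about the image under the unbounded operator $\partial_j^*$. However, if $u$ does not depend on $X_j$, the computation behind the one-sided bound still works with powers of $u$ as coefficients. It gives the following estimate.

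\begin{proposition}[Proposition~\ref{prop:average}]
Let $u$ be a Haar unitary in $W^*(X_i:i\neq j)$. For every polynomial $a$ in $X_1,\dots,X_n$ and every $c\in M$,
\[
\lim_{L\to\infty}\ \sup_{w\in\cU(M)}\Big\|\frac1L\sum_{m=1}^L\partial_j^*\big(u^ma\ten cu^{-m}w\big)\Big\|_2=0.
\]
\end{proposition}

The uniformity in $w$ is what allows us to insert the sequence $(w_k)$ from \eqref{eq:central}. A limit of $\partial_j(w_k)w_k^*$ implements $\partial_j$ on $Q$ in a weak sense. The proposition forces this limit to be zero, so that $\partial_2,\dots,\partial_n$ vanish on $Q$. A Fourier transform argument then identifies their common kernel with $W^*(X_1)$.

For Theorem~\ref{thm:q}, we use a second device from \cite[Section~7]{KLW26}. There the Fock space is split according to the powers of one creation operator, and a long power is seen to suppress the annihilation operators of the other letters. We replace the single letter by the subspace $\cK_\R$ and combine the result with the conditional expectation argument of \cite{BC15,Oza15,BH18}.

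The paper is organized as follows. Section~\ref{sec:prelim} collects the facts we use about conjugate variables and $q$-Araki-Woods algebras. Section~\ref{sec:adjoint} extends $\partial_j^*$ to tensors over $M$ and proves the averaging estimate. Section~\ref{sec:absorption} proves Theorem~\ref{thm:main} and discusses its scope. Section~\ref{sec:fock} contains the estimates on the Fock space, and Section~\ref{sec:q} deduces Theorem~\ref{thm:q}.

\section{Preliminaries}\label{sec:prelim}

Inner products are conjugate-linear in the first variable. The operator norm is $\norm{\cdot}$, and $\cU(M)$ is the unitary group of $M$.

\subsection{Conjugate variables}
Let $(M,\tau)$ be a von Neumann algebra with a faithful normal tracial state, generated by self-adjoint elements $X_1,\dots,X_n$. We view $M$ inside $L^2(M)$, with $\ip xy=\tau(x^*y)$. Let $\cP$ be the $*$-algebra of noncommutative polynomials in $n$ self-adjoint variables, evaluated at $X_1,\dots,X_n$ whenever $\tau$ or a norm is applied. The \emph{free difference quotient} $\partial_j:\cP\to\cP\ten\cP$ is the derivation with $\partial_jX_i=\delta_{ij}1\ten1$, for the bimodule structure $a\cdot(x\ten y)\cdot b=ax\ten yb$. It is coassociative:
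\[
(\partial_j\ten\id)\partial_j=(\id\ten\partial_j)\partial_j .
\]
The tuple has \emph{finite free Fisher information} \cite{Voi98} if there are vectors $\xi_1,\dots,\xi_n\in L^2(M)$, called \emph{conjugate variables}, such that
\[
\ip{\xi_j}{p}=(\tau\ten\tau)(\partial_jp),\qquad p\in\cP .
\]
We assume this throughout Sections~\ref{sec:adjoint} and~\ref{sec:absorption}, except in Proposition~\ref{prop:entropy}. The $\xi_j$ are self-adjoint, and they are nonzero because $\ip{\xi_j}{X_j}=1$. The $X_i$ satisfy no nontrivial polynomial relation \cite{MSW17}. We therefore regard $\cP$ as a subalgebra of $M$, and $\partial_j$ as a densely defined operator from $L^2(M)$ to $L^2(M)\ten L^2(M)$.

Put $D_j=(\id\ten\tau)\partial_j$ and $D_j'=(\tau\ten\id)\partial_j$. Then $D_j'(a^*)=D_j(a)^*$. Applying the definition of $\xi_j$ to $a^*pc^*$ gives Voiculescu's formula \cite{Voi98}: $\cP\ten\cP\subseteq\dom\partial_j^*$, and
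\begin{equation}\label{eq:adjoint}
\partial_j^*(a\ten c)=a\xi_jc-D_j(a)c-aD_j'(c),\qquad a,c\in\cP.
\end{equation}

A \emph{Haar unitary} is a unitary $u$ with $\tau(u^k)=0$ for $k\neq0$. Every diffuse subalgebra of $M$ contains one, and $u^k\to0$ weakly as $|k|\to\infty$.

\subsection{\texorpdfstring{$q$}{q}-Araki-Woods algebras}
Let $q$, $\cH_\R$, $U$, and $\cK_\R$ be as in Theorem~\ref{thm:q}. Let $I$ be the conjugation on the complexification $\cH_\C$. Let $\cH$ be the completion of $\cH_\C$ for the inner product $\ip{\xi}{2A_U(1+A_U)^{-1}\eta}$. The $q$-Fock space $\cF(\cH)=\C\Omega\oplus\bigoplus_{m\geq1}\cH^{\ten m}$ carries the inner product
\[
\ip{\xi_1\cdots\xi_m}{\eta_1\cdots\eta_m}_q=\sum_{\sigma\in S_m}q^{\mathrm{inv}(\sigma)}\prod_{i=1}^m\ip{\xi_i}{\eta_{\sigma(i)}}_{\cH},
\]
where juxtaposition denotes concatenation of tensors. The creation operators $\ell(\xi)\eta=\xi\eta$ are bounded \cite{BS91}. The algebra $M=M_q(\cH_\R,U)$ is generated by $s_q(\xi)=\ell(\xi)+\ell(\xi)^*$ for $\xi\in\cH_\R$. The vector $\Omega$ is cyclic and separating for $M$, and we write $\varphi$ for its state and $J$ for its modular conjugation. If $U$ is trivial, then $\varphi$ is a trace and $M$ is the $q$-Gaussian algebra. For $\eta\in M\Omega$, the \emph{Wick operator} $W(\eta)$ is the element of $M$ with $W(\eta)\Omega=\eta$.

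Put $\cL_\R=\cH_\R\ominus\cK_\R$. The closures $\cK$ and $\cL$ of $\cK_\C$ and $\cL_\C$ in $\cH$ are orthogonal. Let $N$ be generated by $s_q(\xi)$ for $\xi\in\cK_\R$. It is invariant under the modular group, so there is a $\varphi$-preserving normal conditional expectation $E_N:M\to N$. This expectation is implemented by the projection onto $\cF(\cK)=\overline{N\Omega}$. The following facts are standard \cite{BKS97,Boz99,Hia03,Nou04,ABW18}.

\begin{lemma}\label{lem:facts}
Put $C_q=\prod_{i\geq1}(1-|q|^i)^{-1}$.
\begin{enumerate}
\item[(i)] For $\xi\in\cH$, $\eta\in\cH^{\ten m}$, and $\zeta\in\cF(\cH)$, we have $\ell(\xi)^*(\eta\zeta)=(\ell(\xi)^*\eta)\zeta+q^m\eta\,(\ell(\xi)^*\zeta)$.
\item[(ii)] Concatenation $\cH^{\ten m}\ten\cF(\cH)\to\cF(\cH)$ has norm at most $C_q^{1/2}$ for the $q$-inner products.
\item[(iii)] For $\xi_1,\dots,\xi_m\in\cH_\C$, the operator $W(\xi_1\cdots\xi_m)$ is a linear combination of products
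\[
\ell(\xi_{\sigma(1)})\cdots\ell(\xi_{\sigma(k)})\,\ell(I\xi_{\sigma(k+1)})^*\cdots\ell(I\xi_{\sigma(m)})^*,\qquad \sigma\in S_m,\quad 0\leq k\leq m.
\]
These Wick operators span a weakly dense $*$-subalgebra of $M$.
\item[(iv)] For each $m$ there is $\kappa_m<\infty$ such that $\cK^{\ten m}\subseteq N\Omega$ and $\norm{W(\eta)}\leq\kappa_m\norm\eta_q$ for $\eta\in\cK^{\ten m}$. Moreover, $J\cK^{\ten m}=\cK^{\ten m}$.
\end{enumerate}
\end{lemma}

Part (iv) is the only place where the boundedness of $A_U$ on $\cK_\C$ is used. That hypothesis makes $I$ bounded on $\cK$. The estimate then follows from the Wick formula of \cite[Proposition~2.16]{ABW18} and the bounds of \cite{Nou04} on its terms, as recalled in the proof of \cite[Lemma~5.2]{KLW26}.

\section{Adjoints of free difference quotients}\label{sec:adjoint}

In this section we fix $j$ and write $\partial,\xi,D,D'$ for $\partial_j,\xi_j,D_j,D_j'$. We put $B_j=W^*(X_i:i\neq j)$.

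\subsection{An inner product formula}
The next identity is a form of the free Skorokhod isometry; compare \cite{BiS98,Dab10}. The case $c=d=1$ is the tracial version of the computation in \cite[Proposition~3.3]{KLW26}. We give a proof in order to make clear that $\xi$ is never differentiated.

\begin{lemma}\label{lem:skorokhod}
For $a,b,c,d\in\cP$,
\begin{equation}\label{eq:skorokhod}
\ip{\partial^*(a\ten c)}{\partial^*(b\ten d)}
=\ip{\partial^*(b^*a\ten cd^*)}{\xi}
+\ip{a\ten\partial c}{\partial b\ten d}
+\ip{\partial a\ten c}{b\ten\partial d},
\end{equation}
where the last two inner products are taken in $L^2(M)^{\ten3}$.
\end{lemma}

\begin{proof}
For $\zeta\in\cP$, define $\Lambda_\zeta:\cP\ten\cP\to\cP$ by $\Lambda_\zeta(b\ten d)=b\zeta d-D(b)d-bD'(d)$. Coassociativity gives $\partial D=(\id\ten D)\partial$ and $\partial D'=(D'\ten\id)\partial$. Together with the Leibniz rule, this yields
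\[
\partial\Lambda_\zeta(b\ten d)=b\cdot\partial\zeta\cdot d+(\id\ten\Lambda_\zeta)(\partial b\ten d)+(\Lambda_\zeta\ten\id)(b\ten\partial d).
\]
Taking the inner product with $a\ten c$, we get
\[
\begin{aligned}
\ip{\partial^*(a\ten c)}{\Lambda_\zeta(b\ten d)}
={}&\ip{\partial^*(b^*a\ten cd^*)}{\zeta}
+\ip{a\ten c}{(\id\ten\Lambda_\zeta)(\partial b\ten d)}\\
&+\ip{a\ten c}{(\Lambda_\zeta\ten\id)(b\ten\partial d)}.
\end{aligned}
\]
Now let $\zeta\to\xi$ in $L^2(M)$. By \eqref{eq:adjoint}, $\Lambda_\zeta$ converges to $\partial^*$ on each element of $\cP\ten\cP$. In the last two terms of the limit, we move $\partial^*$ to the other side of the inner product. This gives \eqref{eq:skorokhod}.
\end{proof}

\subsection{Extension to the von Neumann algebra}
The bound in part (i) below, and its proof by iteration, are due to Dabrowski \cite{Dab10}. We also need the continuity properties that come with it.

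\begin{proposition}\label{prop:extension}
The algebraic tensor product $M\ten M$ is contained in $\dom\partial^*$. Write $T(a)=\partial^*(a\ten1)$. For $a,c,y,z\in M$, the following hold.
\begin{enumerate}
\item[(i)] $\norm{T(a)}_2\leq\norm\xi_2\norm a$ and $\norm{\partial^*(a\ten c)}_2\leq3\norm\xi_2\norm a\norm c$.
\item[(ii)] On sets bounded in operator norm, the map $(a,c)\mapsto\partial^*(a\ten c)$ is jointly continuous for $\norm\cdot_2$.
\item[(iii)] If $(a_k)$ and $(c_k)$ are bounded in $M$ and $a_k\to0$ weakly, then $\partial^*(a_k\ten c_k)\to0$ weakly in $L^2(M)$.
\item[(iv)] $\ip{\partial^*(a\ten c)}{yz}=\ip{\partial^*(a\ten cz^*)}{y}+\ip{\partial^*(y^*a\ten c)}{z}$.
\item[(v)] $|\ip{\partial^*(a\ten cw)}{w}|\leq\norm c\big(\norm{T(a)}_2+2\norm\xi_2\norm a_2\big)$ for every $w\in\cU(M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let first $a\in\cP$. Lemma~\ref{lem:skorokhod} with $b=a$ and $c=d=1$ gives
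\begin{equation}\label{eq:square}
\norm{T(a)}_2^2=\ip{T(a^*a)}{\xi}.
\end{equation}
Thus $t(a)=\norm{T(a)}_2/\norm\xi_2$ satisfies $t(a)^2\leq t(a^*a)$. Put $h=a^*a$. By iteration, $t(a)\leq t(h^m)^{1/(2m)}$ whenever $m$ is a power of $2$. By \eqref{eq:adjoint} and the Leibniz rule, $t(h^m)\leq\norm h^m+Cm\norm h^{m-1}$ with $C$ independent of $m$. Letting $m\to\infty$, we obtain $t(a)\leq\norm a$.

Suppose next that $(a_k)$ is a bounded sequence in $\cP$ with $\norm{a_k}_2\to0$. The vectors $T(a_k^*a_k)$ are bounded, and
\[
\ip{T(a_k^*a_k)}{p}=\ip{a_k^*a_k}{D(p)}\to0,\qquad p\in\cP.
\]
So they tend to $0$ weakly, and \eqref{eq:square} shows that $\norm{T(a_k)}_2\to0$. Hence $T$ is uniformly continuous for $\norm\cdot_2$ on each ball of $\cP$. By Kaplansky's density theorem, $T$ extends linearly to $M$ with the same bound and the same continuity.

Formula \eqref{eq:adjoint} can be rewritten as
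\begin{equation}\label{eq:three}
\partial^*(a\ten c)=T(a)c+aT(c^*)^*-a\xi c .
\end{equation}
The right side makes sense for $a,c\in M$, and it is jointly continuous on bounded sets. Since $\partial^*$ is closed, $M\ten M\subseteq\dom\partial^*$ and \eqref{eq:three} holds there. This proves (i) and (ii).

The vectors in (iii) are bounded by (i). For $p\in\cP$, we have $\ip{\partial^*(a_k\ten c_k)}{p}=\ip{a_k\ten c_k}{\partial p}\to0$, because $\partial p$ is a finite sum of elementary tensors. This proves (iii).

For $y,z\in\cP$, part (iv) is the Leibniz rule. The general case follows from (ii) and Kaplansky's theorem. Finally, \eqref{eq:three} gives
\[
\ip{\partial^*(a\ten cw)}{w}=\ip{T(a)cw}{w}+\ip{T(w^*c^*)^*-\xi cw}{a^*w}.
\]
Since $\norm{a^*w}_2=\norm a_2$, part (v) follows from (i).
\end{proof}

For $x\in M$, we say that \emph{$\partial_jx=0$ weakly} if $\ip{\partial_j^*(a\ten c)}{x}=0$ for all $a,c\in M$. This holds for polynomials in $(X_i)_{i\neq j}$. By $L^2$-density, it holds for all $x\in B_j$.

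\subsection{A uniform averaging estimate}

\begin{proposition}\label{prop:average}
Let $u\in B_j$ be a Haar unitary, let $a\in\cP$, and let $c\in M$. Then
\[
\lim_{L\to\infty}\ \sup_{w\in\cU(M)}\Big\|\frac1L\sum_{m=1}^L\partial^*\big(u^ma\ten cu^{-m}w\big)\Big\|_2=0.
\]
\end{proposition}

\begin{proof}
Write $\partial a=\sum_ra_r'\ten a_r''$ as a finite sum. Let $b_1,b_2$ be polynomials in $(X_i)_{i\neq j}$, and let $c_1,c_2\in\cP$. Then $\partial(b_ia)=\sum_rb_ia_r'\ten a_r''$. Lemma~\ref{lem:skorokhod} therefore gives
\begin{equation}\label{eq:coefficients}
\begin{aligned}
\ip{\partial^*(b_1a\ten c_1)}{\partial^*(b_2a\ten c_2)}
={}&\ip{\partial^*(a^*b_2^*b_1a\ten c_1c_2^*)}{\xi}
+\sum_r\ip{b_1a}{b_2a_r'}\ip{c_1}{\partial^*(a_r''\ten c_2)}\\
&+\sum_r\ip{b_1a_r'}{b_2a}\ip{\partial^*(a_r''\ten c_1)}{c_2}.
\end{aligned}
\end{equation}
By Proposition~\ref{prop:extension}(ii) and Kaplansky's theorem, \eqref{eq:coefficients} holds for all $b_1,b_2\in B_j$ and $c_1,c_2\in M$.

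Fix $w\in\cU(M)$ and put $v_m=\partial^*(u^ma\ten cu^{-m}w)$. We apply \eqref{eq:coefficients} to $v_m$ and $v_{m'}$, and write $k=m-m'$. Here $b_2^*b_1=u^k$ and $c_1c_2^*=cu^{-k}c^*$. Thus $w$ disappears from the first term. In the two sums, $w$ occurs only in the factors involving $\partial^*$, which are bounded by Proposition~\ref{prop:extension}(i). Hence $|\ip{v_m}{v_{m'}}|\leq\varepsilon(k)$, where
\[
\varepsilon(k)=\big|\ip{\partial^*(a^*u^ka\ten cu^{-k}c^*)}{\xi}\big|
+3\norm\xi_2\norm c^2\sum_r\norm{a_r''}\Big(|\tau(a^*u^{-k}a_r')|+|\tau((a_r')^*u^{-k}a)|\Big).
\]
This bound does not depend on $w$. Since $u^k\to0$ weakly, Proposition~\ref{prop:extension}(iii) shows that $\varepsilon(k)\to0$ as $|k|\to\infty$. Therefore
\[
\Big\|\frac1L\sum_{m=1}^Lv_m\Big\|_2^2\leq\frac1L\sum_{|k|<L}\varepsilon(k)\longrightarrow0
\]
uniformly in $w$.
\end{proof}

\section{Absorption in algebras with finite free Fisher information}\label{sec:absorption}

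\subsection{Asymptotically centralized subalgebras}

\begin{proposition}\label{prop:vanishing}
Let $Q\subseteq M$ be asymptotically centralized, and suppose that $Q\cap B_j$ is diffuse. Then $\partial_jx=0$ weakly for every $x\in Q$.
\end{proposition}

\begin{proof}
Write $\partial=\partial_j$. Let $(w_k)$ be as in \eqref{eq:central}, and let $\omega$ be a free ultrafilter on $\mathbb N$. By Proposition~\ref{prop:extension}(i), we may define
\[
\beta(a,c)=\lim_{k\to\omega}\ip{\partial^*(a\ten cw_k)}{w_k},\qquad a,c\in M.
\]
For $x\in Q$, Proposition~\ref{prop:extension}(iv) gives
\begin{align*}
\ip{\partial^*(a\ten cw_k)}{xw_k}&=\ip{\partial^*(a\ten c)}{x}+\ip{\partial^*(x^*a\ten cw_k)}{w_k},\\
\ip{\partial^*(a\ten cw_k)}{w_kx}&=\ip{\partial^*(a\ten cw_kx^*)}{w_k}+\ip{\partial^*(w_k^*a\ten cw_k)}{x}.
\end{align*}
The left sides have the same limit, by \eqref{eq:central} and Proposition~\ref{prop:extension}(i). In the second line, the last term tends to $0$ by part (iii) of that proposition. In the term before it, part (ii) allows us to replace $w_kx^*$ by $x^*w_k$. We conclude that
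\begin{equation}\label{eq:inner}
\ip{\partial^*(a\ten c)}{x}=\beta(a,cx^*)-\beta(x^*a,c),\qquad x\in Q,\quad a,c\in M.
\end{equation}
It remains to show that $\beta=0$.

Choose a Haar unitary $u\in Q\cap B_j$. Apply \eqref{eq:inner} with $x=u^{-m}$ and with $cu^{-m}$ in place of $c$. The left side vanishes because $x\in B_j$. Thus $\beta(a,c)=\beta(u^ma,cu^{-m})$ for every $m$. Averaging over $m$, we obtain
\[
|\beta(a,c)|\leq\sup_{w\in\cU(M)}\Big\|\frac1L\sum_{m=1}^L\partial^*\big(u^ma\ten cu^{-m}w\big)\Big\|_2,\qquad L\geq1.
\]
By Proposition~\ref{prop:average}, $\beta(a,c)=0$ for all $a\in\cP$ and $c\in M$. Parts (ii) and (v) of Proposition~\ref{prop:extension} show that $\beta(\cdot,c)$ is continuous for $\norm\cdot_2$ on bounded sets. So $\beta=0$ by Kaplansky's theorem.
\end{proof}

\subsection{The common kernel of the difference quotients}
Let $B=W^*(X_1)$, and let $E_B$ be the trace-preserving conditional expectation onto $B$. Let $\mu$ be the distribution of $X_1$. Put $u_t=e^{itX_1}$ and $\hat\mu(t)=\tau(u_t)$. The following regularity statement is well known. We include a short proof.

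\begin{lemma}\label{lem:density}
The measure $\mu$ has a density $\rho\in L^2(\R)$. In particular, $B$ is diffuse, and $u_t\to0$ weakly as $|t|\to\infty$.
\end{lemma}

\begin{proof}
The Taylor polynomials of $u_t$ converge to $u_t$ in norm, and their images under $\partial_1$ converge to $i\int_0^tu_s\ten u_{t-s}\,ds$. Hence, for $t>0$,
\[
\ip{\partial_1^*(u_t\ten1)}{u_t}=i\int_0^t\tau(u_{s-t})\tau(u_{t-s})\,ds=i\int_0^t|\hat\mu(s)|^2\,ds.
\]
By Proposition~\ref{prop:extension}(i), the left side has modulus at most $\norm{\xi_1}_2$. So $\hat\mu\in L^2(\R)$, and Plancherel's theorem gives the density. The weak convergence follows from the Riemann-Lebesgue lemma.
\end{proof}

\begin{proposition}\label{prop:kernel}
Let $x\in M$, and suppose that $\partial_jx=0$ weakly for $j=2,\dots,n$. Then $x\in B$.
\end{proposition}

\begin{proof}
Put $z=x-E_B(x)$. Then $E_B(z)=0$, and $\partial_jz=0$ weakly for $j\geq2$. We show that $z=0$.

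For $p\in\cP$, write $\partial_jp=\sum p_j'\ten p_j''$. Telescoping on monomials gives Voiculescu's identity
\[
\sum_{j=1}^n\sum\big(p_j'X_j\ten p_j''-p_j'\ten X_jp_j''\big)=p\ten1-1\ten p.
\]
Taking the inner product with $a\ten c$ and using the density of $\cP$, we obtain
\begin{equation}\label{eq:telescope}
\sum_{j=1}^n\partial_j^*\big(aX_j\ten c-a\ten X_jc\big)=\tau(c)a-\tau(a)c,\qquad a,c\in M.
\end{equation}

Consider the function $f(t)=\ip{z}{\partial_1^*(zu_t\ten u_{-t})}$. By Proposition~\ref{prop:extension}(i), it is continuously differentiable, with
\[
f'(t)=i\ip{z}{\partial_1^*\big(zu_tX_1\ten u_{-t}-zu_t\ten X_1u_{-t}\big)}.
\]
Apply \eqref{eq:telescope} with $a=zu_t$ and $c=u_{-t}$. The terms with $j\geq2$ are orthogonal to $z$. Moreover, $\tau(zu_t)=0$ because $E_B(z)=0$. Therefore
\[
f'(t)=i\,\overline{\hat\mu(t)}\,\tau(z^*zu_t).
\]
Write $E_B(z^*z)=h(X_1)$, where $h\geq0$ is a bounded Borel function. Then $\hat\mu(t)$ and $\tau(z^*zu_t)$ are the Fourier transforms of $\rho$ and $h\rho$. Both functions lie in $L^2(\R)$, so Plancherel's theorem gives
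\[
\int_\R f'(t)\,dt=2\pi i\int_\R h(s)\rho(s)^2\,ds.
\]
On the other hand, $zu_t\to0$ weakly by Lemma~\ref{lem:density}. Proposition~\ref{prop:extension}(iii) then shows that $f(t)\to0$ as $t\to\pm\infty$. So the integral is zero, and $h=0$ almost everywhere for $\mu$. Hence $\tau(z^*z)=0$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $Q$ is asymptotically centralized. For each $j\geq2$, the algebra $Q\cap B_j$ contains $Q\cap B$, so it is diffuse. By Proposition~\ref{prop:vanishing}, $\partial_jx=0$ weakly for all $x\in Q$ and $j\geq2$. Proposition~\ref{prop:kernel} gives $Q\subseteq B$.

Suppose now that $Q$ is amenable. It is diffuse and has separable predual. By Connes' theorem \cite{Con76}, it is generated by an increasing sequence of finite-dimensional subalgebras $Q_k$. Each $Q_k'\cap Q$ is diffuse, so it contains a Haar unitary. Fix a dense sequence $(y_i)$ in $L^2(M)$. Let $w_k$ be a power of that Haar unitary such that $|\ip{y_i}{w_k}|<1/k$ for $i\leq k$. Then $(w_k)$ satisfies \eqref{eq:central}, and the first case applies.

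Finally, $B$ is abelian, and it is diffuse by Lemma~\ref{lem:density}. So every amenable subalgebra containing $B$ is equal to $B$.
\end{proof}

\begin{corollary}\label{cor:examples}
Let $n\geq2$, and let $(X_1,\dots,X_n)$ be one of the following.
\begin{enumerate}
\item[(i)] A $q$-Gaussian system with $|q|<1$, or a mixed $q$-Gaussian system with $\max|q_{ij}|<1$.
\item[(ii)] A bounded self-adjoint tuple whose conjugate variables are the cyclic derivatives of a self-adjoint polynomial potential.
\item[(iii)] A tuple $X_i=Z_i+\varepsilon S_i$, where $\varepsilon>0$, the $Z_i$ are arbitrary self-adjoint elements of a tracial von Neumann algebra, and $(S_i)$ is a free semicircular system free from $(Z_i)$.
\end{enumerate}
For every nonzero $t\in\R^n$, the conclusions of Theorem~\ref{thm:main} hold for $W^*(\sum_it_iX_i)\subseteq W^*(X_1,\dots,X_n)$.
\end{corollary}

\begin{proof}
These tuples have finite free Fisher information. This is proved in \cite{MS23,Kum23} for (i) and in \cite{Voi98} for (iii), and it is part of the assumption in (ii). An invertible real linear change of the $X_i$ transforms the conjugate variables by the inverse transpose. So we may take $\sum_it_iX_i$ as the first variable.
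\end{proof}

We close this section by showing that the hypothesis cannot be weakened to finiteness of the microstates free entropy $\chi$. We use three facts from \cite{Voi94}. The entropy of a free semicircular pair is finite. We have $\chi(X,Y+p(X))=\chi(X,Y)$ for every real polynomial $p$. Finally, $\chi$ is upper semicontinuous under convergence in distribution of uniformly bounded tuples.

\begin{proposition}\label{prop:entropy}
There are self-adjoint elements $X,Y$ of a tracial von Neumann algebra such that $\chi(X,Y)>-\infty$ and $W^*(X)$ is not maximal abelian in $W^*(X,Y)$.
\end{proposition}

\begin{proof}
Let $X$ be semicircular. Let $Z$ be a self-adjoint unitary of trace zero which commutes with $X$ and is classically independent of it. Let $S$ be a semicircular element free from $\{X,Z\}$, and put $Y=Z+S$.

Choose real polynomials $p_k$ with $\norm{p_k(X)}\leq1$ and $\norm{p_k(X)-\operatorname{sign}\sin(kX)}_2\to0$. Then $(X,p_k(X))\to(X,Z)$ in distribution. By freeness, $(X,S+p_k(X))\to(X,Y)$ in distribution. The three facts above give $\chi(X,Y)\geq\chi(X,S)>-\infty$.

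Let $u\in W^*(X)$ be a Haar unitary. The elements $u^mSu^{-m}$ are pairwise orthogonal, so $\frac1L\sum_{m=1}^Lu^mYu^{-m}\to Z$ in $L^2$. Hence $Z\in W^*(X,Y)$. It commutes with $X$ and does not belong to $W^*(X)$.
\end{proof}

\section{Operator-norm estimates on the \texorpdfstring{$q$}{q}-Fock space}\label{sec:fock}

We now turn to the setting of Theorem~\ref{thm:q}, so that $M=M_q(\cH_\R,U)$ and $N=M_q(\cK_\R,U)$. Put
\[
\cF_0=\bigcap_{k\in\cK}\ker\ell(k)^*\subseteq\cF(\cH).
\]
For one-dimensional $\cK$, the next lemma is the decomposition used in \cite[Section~7]{KLW26}.

\begin{lemma}\label{lem:wold}
Concatenation defines a unitary $V:\cF(\cK)\ten\cF_0\to\cF(\cH)$. For $k\in\cK$ and $x\in N$,
\[
V^*\ell(k)V=\ell(k)|_{\cF(\cK)}\ten1,\qquad V^*xV=x|_{\cF(\cK)}\ten1 .
\]
\end{lemma}

\begin{proof}
Let $k\in\cK$, $\eta\in\cK^{\ten m}$, and $\zeta\in\cF_0$. By Lemma~\ref{lem:facts}(i), $\ell(k)^*(\eta\zeta)=(\ell(k)^*\eta)\zeta$. Induction on the degree of $\eta$ gives $\ip{\eta\zeta}{\eta'\zeta'}_q=\ip\eta{\eta'}_q\ip\zeta{\zeta'}_q$. So $V$ is an isometry, and it intertwines both $\ell(k)$ and $\ell(k)^*$.

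The space $\cF_0$ is the closed span of its homogeneous vectors. The same is then true of $\ran V$ and of its orthogonal complement. This complement is invariant under each $\ell(k)^*$. If it were nonzero, a nonzero homogeneous vector of least degree in it would belong to $\cF_0\subseteq\ran V$, which is impossible. Thus $V$ is unitary. The formula for $x$ holds for the generators of $N$, and hence for all of $N$.
\end{proof}

For $n\geq1$, let $P_n$ be the projection of $\cF(\cK)$ onto the tensors of degree less than $n$. Put
\[
e_n=V(P_n\ten1)V^*,\qquad e_n^\perp=1-e_n .
\]
The first estimate says that small projections of $N$ are almost orthogonal to $e_n$.

\begin{lemma}\label{lem:small}
For each $n$ there is $c_n<\infty$ such that $\norm{pe_n}^2\leq c_n\varphi(p)$ for every projection $p\in N$.
\end{lemma}

\begin{proof}
Let $\eta\in\ran P_n$. By Lemma~\ref{lem:facts}(iv), the operator $y=JW(J\eta)J\in M'$ satisfies $y\Omega=\eta$ and $\norm y\leq\kappa\norm\eta_q$, where $\kappa=\sum_{m<n}\kappa_m$. Hence
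\[
\norm{p\eta}_q=\norm{yp\Omega}_q\leq\kappa\norm\eta_q\,\varphi(p)^{1/2}.
\]
By Lemma~\ref{lem:wold}, $\norm{pe_n}=\norm{p|_{\cF(\cK)}P_n}$. So we can take $c_n=\kappa^2$.
\end{proof}

The second estimate says that compression by $e_n^\perp$ removes every Wick operator involving a letter outside $\cK$.

\begin{lemma}\label{lem:compress}
Let $\xi_1,\dots,\xi_m\in\cK_\C\cup\cL_\C$, and suppose that at least one $\xi_i$ belongs to $\cL_\C$. Then
\[
\lim_{n\to\infty}\norm{e_n^\perp W(\xi_1\cdots\xi_m)e_n^\perp}=0.
\]
\end{lemma}

\begin{proof}
Let $g\in\cL$. For $\eta\in\cK^{\ten r}$ and $\zeta\in\cF_0$, Lemma~\ref{lem:facts}(i) gives $\ell(g)^*(\eta\zeta)=q^r\eta\,(\ell(g)^*\zeta)$. So on $\cK^{\ten r}\ten\cF_0$, the operator $\ell(g)^*V$ equals $q^r(1\ten\ell(g)^*)$ followed by concatenation. By Lemma~\ref{lem:facts}(ii), its norm there is at most $C_q^{1/2}|q|^r\norm{\ell(g)}$. Summing over $r\geq n$, we get
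\begin{equation}\label{eq:decay}
\norm{\ell(g)^*e_n^\perp}\leq\frac{C_q^{1/2}\norm{\ell(g)}}{1-|q|}\,|q|^n .
\end{equation}
For $k\in\cK$ and $n\geq2$, Lemma~\ref{lem:wold} shows that $\ell(k)^*$ maps $\ran e_n^\perp$ into $\ran e_{n-1}^\perp$.

Let $Y$ be one of the products in Lemma~\ref{lem:facts}(iii). Note that $I$ preserves both $\cK_\C$ and $\cL_\C$. Suppose that some annihilation operator in $Y$ has its letter in $\cL$, and consider the rightmost one. The factors to its right map $\ran e_n^\perp$ into $\ran e_{n-m}^\perp$ for $n>m$. Hence $\norm{Ye_n^\perp}\to0$ by \eqref{eq:decay}. Otherwise, some creation operator in $Y$ has its letter in $\cL$. The same argument applied to $Y^*$ then gives $\norm{e_n^\perp Y}\to0$. There are finitely many products $Y$, so the lemma follows.
\end{proof}

\section{Amenable absorption in \texorpdfstring{$q$}{q}-Araki-Woods algebras}\label{sec:q}

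We use one more known fact. Every diffuse von Neumann algebra with separable predual has a faithful normal state whose centralizer is diffuse (see \cite{CS78} and \cite[Lemma~2.1]{HU16}).

\begin{proof}[Proof of Theorem~\ref{thm:q}]
Let $A\subseteq Q\cap N$ be diffuse, and let $E_A:M\to A$ and $E_Q:M\to Q$ be faithful normal conditional expectations. Choose a faithful normal state $\psi_A$ on $A$ whose centralizer $A_0$ is diffuse. Then $\psi=\psi_A\circ E_A|_Q$ is a faithful normal state on $Q$, and $A_0$ lies in its centralizer.

Since $Q$ is injective, $E_Q$ extends to a unital completely positive map $\Phi:B(\cF(\cH))\to Q$. This map is the identity on $Q$, so it is $Q$-bimodular. The state $\theta=\psi\circ\Phi$ therefore satisfies $\theta(bY)=\theta(Yb)$ for all $b\in A_0$ and $Y\in B(\cF(\cH))$.

Fix $n\geq1$ and $\varepsilon>0$. Since $A_0$ is diffuse, there are orthogonal projections $p_1,\dots,p_r\in A_0$ with sum $1$ and $\varphi(p_i)\leq\varepsilon$. By Lemma~\ref{lem:small},
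\[
\theta(e_n)=\theta\Big(\sum_{i=1}^rp_ie_np_i\Big)\leq\max_i\norm{p_ie_n}^2\leq c_n\varepsilon .
\]
Hence $\theta(e_n)=0$. Since $\psi$ is faithful, $\Phi(e_n)=0$. The Schwarz inequality now gives $\Phi(Y)=\Phi(e_n^\perp Ye_n^\perp)$ for all $Y\in B(\cF(\cH))$ and all $n$.

Let $x=W(\xi_1\cdots\xi_m)$ with letters in $\cK_\C\cup\cL_\C$. If some letter lies in $\cL_\C$, then $E_N(x)=0$, and Lemma~\ref{lem:compress} gives
\[
E_Q(x)=\lim_{n\to\infty}\Phi(e_n^\perp xe_n^\perp)=0.
\]
Otherwise $x\in N$. In both cases $E_Q(x)=E_Q(E_N(x))$. By Lemma~\ref{lem:facts}(iii) and normality, $E_Q=E_Q\circ E_N$ on $M$.

Now let $v\in\cU(Q)$ and put $y=E_N(v)$. Then $E_Q(y)=v$, so
\[
1=v^*v\leq E_Q(y^*y)\leq1.
\]
Since $y^*y\leq1$ and $E_Q$ is faithful, we get $y^*y=1$. Hence $\norm{(v-y)\Omega}_q^2=\varphi(v^*v)-\varphi(y^*y)=0$, and $v=y\in N$. This proves that $Q\subseteq N$.

For the last assertion, let $U$ be trivial and let $\cK_\R=\R e$ for a unit vector $e$. Then $\varphi$ is a trace, so every subalgebra of $M$ is with expectation. The algebra $N=W^*(s_q(e))$ is abelian. It is diffuse because the $q$-Gaussian distribution has no atoms \cite{BKS97}. Thus every amenable subalgebra containing $N$ is equal to $N$.
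\end{proof}

Two questions remain. We do not know whether Theorem~\ref{thm:main} holds for $B=W^*(X_1,\dots,X_k)$ with $1<k<n$. Proposition~\ref{prop:vanishing} applies to that case, but our proof of Proposition~\ref{prop:kernel} does not. We also do not know whether the boundedness assumption in Theorem~\ref{thm:q} can be removed.

\begin{thebibliography}{CFRW10}

\bibitem[AJW26]{AJW26} T. Amrutam, D. Jekel, and M. Wasilewski, \emph{Simplicity of $q$-Gaussian $C^*$-algebras}, arXiv:2606.10723.

\bibitem[ABW18]{ABW18} S. Avsec, M. Brannan, and M. Wasilewski, \emph{Complete metric approximation property for $q$-Araki-Woods algebras}, J. Funct. Anal. \textbf{274} (2018).

\bibitem[BiS98]{BiS98} P. Biane and R. Speicher, \emph{Stochastic calculus with respect to free Brownian motion and analysis on Wigner space}, Probab. Theory Related Fields \textbf{112} (1998).

\bibitem[BM17]{BM17} P. Bikram and K. Mukherjee, \emph{Generator masas in $q$-deformed Araki-Woods von Neumann algebras and factoriality}, J. Funct. Anal. \textbf{273} (2017).

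\bibitem[BC15]{BC15} R. Boutonnet and A. Carderi, \emph{Maximal amenable von Neumann subalgebras arising from maximal amenable subgroups}, Geom. Funct. Anal. \textbf{25} (2015).

\bibitem[BH18]{BH18} R. Boutonnet and C. Houdayer, \emph{Amenable absorption in amalgamated free product von Neumann algebras}, Kyoto J. Math. \textbf{58} (2018).

\bibitem[Bo\.z99]{Boz99} M. Bo\.zejko, \emph{Ultracontractivity and strong Sobolev inequality for $q$-Ornstein-Uhlenbeck semigroup $(-1<q<1)$}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. \textbf{2} (1999).

\bibitem[BKS97]{BKS97} M. Bo\.zejko, B. K\"ummerer, and R. Speicher, \emph{$q$-Gaussian processes: non-commutative and classical aspects}, Comm. Math. Phys. \textbf{185} (1997).

\bibitem[BS91]{BS91} M. Bo\.zejko and R. Speicher, \emph{An example of a generalized Brownian motion}, Comm. Math.\ Phys. \textbf{137} (1991).

\bibitem[CFRW10]{CFRW10} J. Cameron, J. Fang, M. Ravichandran, and S. White, \emph{The radial masa in a free group factor is maximal injective}, J. Lond. Math. Soc. \textbf{82} (2010).

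\bibitem[Con76]{Con76} A. Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976).

\bibitem[CS78]{CS78} A. Connes and E. St{\o}rmer, \emph{Homogeneity of the state space of factors of type $\mathrm{III}_1$}, J. Funct. Anal. \textbf{28} (1978).

\bibitem[Dab10]{Dab10} Y. Dabrowski, \emph{A note about proving non-$\Gamma$ under a finite non-microstates free Fisher information assumption}, J. Funct. Anal. \textbf{258} (2010).

\bibitem[DI16]{DI16} Y. Dabrowski and A. Ioana, \emph{Unbounded derivations, free dilations, and indecomposability results for $\mathrm{II}_1$ factors}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem[HJNS21]{HJNS21} B. Hayes, D. Jekel, B. Nelson, and T. Sinclair, \emph{A random matrix approach to absorption in free products}, Int. Math. Res. Not. (2021).

\bibitem[Hia03]{Hia03} F. Hiai, \emph{$q$-deformed Araki-Woods algebras}, in: Operator algebras and mathematical physics (Constan\c{t}a, 2001), Theta, Bucharest, 2003.

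\bibitem[Hou15]{Hou15} C. Houdayer, \emph{Gamma stability in free product von Neumann algebras}, Comm. Math. Phys. \textbf{336} (2015).

\bibitem[HU16]{HU16} C. Houdayer and Y. Ueda, \emph{Asymptotic structure of free product von Neumann algebras}, Math. Proc. Cambridge Philos. Soc. \textbf{161} (2016).

\bibitem[Jek22]{Jek22} D. Jekel, \emph{Conditional expectation, entropy, and transport for convex Gibbs laws in free probability}, Int. Math. Res. Not. (2022).

\bibitem[Kum23]{Kum23} M. Kumar, \emph{Conjugate variables approach to mixed $q$-Araki-Woods algebras: factoriality and non-injectivity}, J. Math. Phys. \textbf{64} (2023).

\bibitem[KLW26]{KLW26} M. Kumar, X.-Q. Lu, and S. Wang, \emph{Selflessness of $q$-Araki-Woods $C^*$-algebras}, arXiv:2611.39154.

\bibitem[MSW17]{MSW17} T. Mai, R. Speicher, and M. Weber, \emph{Absence of algebraic relations and of zero divisors under the assumption of full non-microstates free entropy dimension}, Adv. Math. \textbf{304} (2017).

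\bibitem[MS23]{MS23} A. Miyagawa and R. Speicher, \emph{A dual and conjugate system for $q$-Gaussians for all $q$}, Adv. Math. \textbf{413} (2023).

\bibitem[Nou04]{Nou04} A. Nou, \emph{Non injectivity of the $q$-deformed von Neumann algebra}, Math. Ann. \textbf{330} (2004).

\bibitem[Oza15]{Oza15} N. Ozawa, \emph{A remark on amenable von Neumann subalgebras in a tracial free product}, Proc. Japan Acad. Ser. A \textbf{91} (2015).

\bibitem[PSW18]{PSW18} S. Parekh, K. Shimada, and C. Wen, \emph{Maximal amenability of the generator subalgebra in $q$-Gaussian von Neumann algebras}, J. Operator Theory \textbf{80} (2018).

\bibitem[Pop83]{Pop83} S. Popa, \emph{Maximal injective subalgebras in factors associated with free groups}, Adv. Math. \textbf{50} (1983).

\bibitem[Ric05]{Ric05} \'E. Ricard, \emph{Factoriality of $q$-Gaussian von Neumann algebras}, Comm. Math. Phys. \textbf{257} (2005).

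\bibitem[Voi94]{Voi94} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, II}, Invent. Math. \textbf{118} (1994).

\bibitem[Voi98]{Voi98} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, V. Noncommutative Hilbert transforms}, Invent. Math. \textbf{132} (1998).

\bibitem[Wen17]{Wen17} C. Wen, \emph{Singularity of the generator subalgebra in $q$-Gaussian algebras}, Proc. Amer. Math. Soc. \textbf{145} (2017).

\end{thebibliography}

\end{document}
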